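# Deleting $k$ Vertices to Reach Any Minor-Closed Class in $O^\star((1+\epsilon)^k)$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a proper minor-closed graph class $\mathcal C$. In $\mathcal C$-Deletion, one must delete at most $k$ vertices from a given graph so that the remainder belongs to $\mathcal C$. Forests give Feedback Vertex Set, and planar graphs give Vertex Planarization. For the former, Li and Nederlof lowered the base of the running time from $3$ to $2.7$, and subexponential algorithms have recently appeared. For the latter, the literature contains no algorithm with any constant base. For general $\mathcal C$, the best published dependence on $k$ is $2^{O(k^{16})}$.

We show that every base above one can be achieved for every class: for all $\mathcal C$ and $\epsilon>0$, $\mathcal C$-Deletion has a randomized $O^\star((1+\epsilon)^k)$ time algorithm. First, we cut the input into regions by deleting irrelevant edges in zones that the solution avoids. Second, we compute the partial solutions of each region and represent them by subgraphs of a sparse host graph. Third, we combine the regions through equality constraints, which we solve algebraically.

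## 1 Introduction

Feedback Vertex Set (FVS) asks for at most $k$ vertices whose removal leaves a forest. Replacing forests by a proper minor-closed class $\mathcal C$ gives the problem $\mathcal C$-Deletion. Other special cases are Vertex Cover, Vertex Planarization, and deletion to bounded treewidth or bounded genus. All these problems are fixed-parameter tractable [RS95, RS04], so the question is how fast their running times must grow with $k$.

Li and Nederlof [LN20] asked whether the algorithms for FVS are close to a computational barrier. They also pointed to planarization and treewidth deletion as problems for which FVS is the starting point. We address their question for the whole family.

**Earlier algorithms.** Figure 1 summarizes the history. As usual, $O^\star$ hides factors polynomial in the number $n$ of vertices. Single-exponential algorithms are known when $\mathcal C$ excludes a planar graph, with a base that depends on $\mathcal C$. Kim et al. [KLP+16] asked for one in any other case, and Jansen and Włodarczyk [JW22] list this question as open for planarization.

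The Exponential Time Hypothesis (ETH) would keep the base away from one. Two recent manuscripts refute it [Ope26, Ant26]. Using their satisfiability algorithms, Kundu et al. [KPS+26] obtain $O^\star(2^{o(k)})$ time for Vertex Cover and FVS, and Tsur [Tsu26] does so for deletion to certain classes of forests.

| Reference | Class $\mathcal C$ | Dependence on $k$ |
|---|---|---|
| Becker et al. [BBG00] | forests | $4^k$ |
| Cygan et al. [CNP+11] | forests | $3^k$ |
| Li and Nederlof [LN20] | forests | $2.7^k$ |
| Kundu et al. [KPS+26] | forests | $2^{o(k)}$ |
| Fomin et al. [FLMS12], Kim et al. [KLP+16] | excludes a planar graph | $2^{O(k)}$ |
| Jansen et al. [JLS14] | planar graphs | $2^{O(k\log k)}$ |
| Morelle et al. [MSST23] | any | $2^{\mathrm{poly}(k)}$ |
| Gorsky et al. [GSW26] | any | $2^{O(k^{16})}$ |
| this paper | any | $(1+\epsilon)^k$ |

*Figure 1: Algorithms for $\mathcal C$-Deletion.*

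**Our contributions.**

**Theorem 1.** *For every proper minor-closed class $\mathcal C$ and every $\epsilon>0$, there is a randomized algorithm that solves $\mathcal C$-Deletion in time $O^\star((1+\epsilon)^k)$.*

The degree of the hidden polynomial depends on $\mathcal C$ and $\epsilon$. Theorem 1 is therefore weaker than a bound of $2^{o(k)}n^{O(1)}$, and it does not improve on [KPS+26] for FVS itself. When $\mathcal C$ excludes a planar graph, the polynomial kernel of [FLMS12] makes the degree independent of $\epsilon$. Since $k\le n$, we also obtain an exact algorithm.

**Corollary 1.** *For every such $\mathcal C$ and $\epsilon$, a largest induced subgraph in $\mathcal C$ can be found in randomized time $O((1+\epsilon)^n)$.*

**Our Techniques.** Iterative compression [RSV04] supplies a set $X$ of size at most $k+1$ with $G-X\in\mathcal C$. The graph $G-X$ may have no small separators. We find many nested zones in it, in the spirit of Baker's layering [Bak94], and guess one that the solution nearly avoids. Deleting irrelevant edges then turns this zone into a small separator.

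A region with $t$ boundary vertices is equivalent to a graph of size $O(t)$ [BST23], which leaves $2^{O(t\log t)}$ possible behaviors. We show that far fewer occur when at most $t$ vertices are deleted from one fixed graph. After a guess of $\delta t$ bits, for any fixed $\delta>0$, they are subgraphs of a single graph of size $O(t)$. This uses a probabilistic reduction in the tradition of [BBG00, LN20]. Sampling and sparsification are also used for FVS in [KPS+26].

It remains to choose one subgraph per region so that the union is in $\mathcal C$. We reduce this to the following problem, for which brute force takes time $2^{L\lambda}$.

**Lemma 1.** *Let $d$ be a sufficiently large power of two and $L=2^d$. Suppose we are given lists $\mathcal X_1,\dots,\mathcal X_L$ of at most $2^\lambda$ entries each, and for all $i\ne j$ a function $f_{ij}$ on $\mathcal X_i$ with values of length $\mathrm{poly}(\lambda)$. If there are $x_i\in\mathcal X_i$ with $f_{ij}(x_i)=f_{ji}(x_j)$ for all $i\neq j$, they can be found with high probability in time $O_d(1)\cdot2^{O(L\lambda/d^{1/200})}$.*

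Lemma 1 rests on a fast evaluation of tensor networks (Lemma 14), which we derive from a variant of Hrubeš's sum-of-squares construction [Hru24]. Lemma 14 itself contradicts the ETH. That conclusion belongs to [Ope26, Ant26], whose arguments may overlap with ours, and we claim no priority for the lemma. We need it for large alphabets, so we prove it directly. Nothing below depends on those two manuscripts.

**Paper Organization.** Section 2 lists the known results we use. Section 3 constructs separators, and Section 4 gives the probabilistic reduction. Section 5 combines them into a single-exponential algorithm. Section 6 uses it as a subroutine to prove Theorem 1. The step that combines the regions is proved in Section 7.

## 2 Preliminaries

Fix $\mathcal C$ and $h\ge4$ with $K_h\notin\mathcal C$. *Minor-free* means $K_h$-minor-free. A *solution* of $G$ is a set $S$ with $G-S\in\mathcal C$. Solutions can be verified in polynomial time [RS95, RS04], so our algorithms have no false positives. We write $N(D)$ for the set of neighbors of $D$ outside $D$. Logarithms are binary.

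Sections 3–5 use a parameter $\delta>0$ and constants $\Delta\ge h$ and $\kappa$, which Lemma 7 determines from $\delta$. Hidden constants in these sections depend on $\mathcal C$ and $\delta$.

**Neighborhoods.** Given $Y\subseteq V(G)$, a connected set outside $Y$ is *heavy* if it has at least $\Delta$ neighbors in $Y$, and *light* otherwise. Two different sets are *similar* if both are light and have the same neighbors in $Y$. The *variety* of a family of disjoint connected sets is its number of similarity classes.

**Equivalence.** For graphs $J,J''$ containing a set $B$, let $J\oplus J''$ be their disjoint union with the two copies of $B$ identified. Write $J\equiv_BJ'$ if
$$(J\oplus J'')-D\in\mathcal C\iff(J'\oplus J'')-D\in\mathcal C$$
for all $J''$ and all $D\subseteq B$. Equivalence is preserved by shrinking $B$, by deleting vertices of $B$, and by gluing along $B$. For bounded $|B|$, every graph is equivalent to one of bounded size, which can be found in polynomial time by computing folios [RS95].

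**Minor-Free Graphs.** We use the following facts.

**(F1)** There is $c_0=c_0(h)$ such that for a minor-free graph $G$, a set $Y$, and disjoint connected sets $D_i$ outside $Y$, each of the following is at most $c_0(|Y|+1)$:

- the number of edges of $G[Y]$;
- the number of distinct sets $N(D_i)\cap Y$;
- the number of sets $D_i$ with at least $h$ neighbors in $Y$.

To see this, contract $D_i$ into a neighbor in $Y$ whenever that creates a new edge on $Y$. The remaining neighborhoods are cliques of a minor on $Y$, and this minor has bounded degeneracy.

**(F2)** There are $2^{O(m)}$ minor-free graphs on $m$ vertices up to isomorphism [AFS12].

**(F3)** For fixed $r$, given a minor-free graph and $m\ge1$, one can find in time $O^\star(2^{O(m)})$ either $m+1$ disjoint $r$-walls or a tree decomposition of width $O(\sqrt m)$ [DH08, SST24].

**(F4)** Given a minor-free graph $H$ and $q\ge1$, one can partition $V(H)$ in polynomial time into $Z_1,\dots,Z_q$ so that, for every $i$, contracting the components of $H[Z_i]$ gives treewidth $O(q)$ [BLL+24].

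**Flat Walls.** We follow [SST24]. A flat wall comes with a vertex set, its *compass*, and a subset $\Omega$ of the compass. Only vertices of $\Omega$ have neighbors outside the compass. The other requirements concern only $\Omega$ and the graph induced by the compass.

**(F5)** There is $a=a(h)$ such that for all $q,r$ there is $r'$ with the following property. Given an $r'$-wall $W$ in a minor-free graph $H$, one can find in polynomial time a set $A$ with $|A|\le a$ and $q$ disjoint connected sets $P\subseteq V(H)\setminus A$. Each $P$ meets $W$, satisfies $N(P)\subseteq A\cup V(W)$, and contains the compass of a flat $r$-wall of $H-A$.

This is the Flat Wall Theorem [RS95, KTW18] in the version of [SST24], where the flat wall has the same interior as a subwall of $W$. Inside it, take $q$ large subwalls far from each other and from the perimeter. For each, delete its perimeter from $H-A$ and let $P$ be the component containing its center. Flatness makes these components disjoint. Each contains the compass of a tilt of the central $r$-subwall.

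**(F6)** For every $a'$ there is $r$ with the following property. Given $G$, a set $A$ with $|A|\le a'$, and a flat $r$-wall of $G-A$ with compass $K$, one can find in polynomial time a cycle $C$ of $G[K]$ with $G-V(C)\equiv_{V(G)\setminus K}G$.

This is the irrelevant-wall theorem of [BST23]: deleting the central part of a large regular homogeneous flat wall preserves all minors of bounded size. One finds a subwall that is homogeneous for all subsets of $A$ as in [SST23, SST24], computing the folios of flaps by [GKMW11]. These conditions depend only on $G[K\cup A]$. Thus the theorem applies to the same subwall in every graph $(G\oplus J'')-D$.

From now on, let $r_1$ be given by (F6) for $a'=a+\Delta$. A *wall* is an $r'$-wall, with $r'$ given by (F5) for $r=r_1$ and $q=2^a(a+4)$. We call the sets $P$ of (F5) *patches*, and $A$ their *apex set*.

## 3 Walls and Separators

In this section we create small separators by deleting irrelevant edges. Because (F6) gives a whole cycle, we can always delete an edge outside any prescribed forest. The forest will record the connectivity that we need to keep.

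**Lemma 2.** *Given $(2a+1)t$ disjoint walls in a minor-free graph, one can find in polynomial time $t$ disjoint patches of these walls, each with its own apex set.*

*Proof.* Apply (F5) to each wall $W_j$, obtaining an apex set $A_j$. Each $A_j$ meets at most $a$ walls. So we can greedily select $t$ walls such that $A_j$ avoids $W_{j'}$ whenever $j\ne j'$. For each, retain $a+4$ patches with the same neighbors in $A_j$.

Let $P,P'$ be patches of different walls $W_j,W_{j'}$. We claim:

$(*)$ *If $P'$ meets $N(P)\cup V(W_j)$, then $P'$ contains three patches of $W_j$.*

If $P'$ meets $W_j$, it contains $W_j$, since $W_j$ avoids $N(P')$. Otherwise it contains a vertex of $A_j$ adjacent to all patches of $W_j$. In both cases, each patch of $W_j$ lies in $P'$ or meets $N(P')\subseteq A_{j'}\cup V(W_{j'})$. At most $a$ of them meet $A_{j'}$. At most one meets $W_{j'}$, because such a patch contains $W_{j'}$. This proves $(*)$.

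Keep the two smallest patches of each wall. Suppose kept patches $P,P'$ intersect and $|P|\le|P'|$. By $(*)$ with the roles exchanged, no patch of $W_j$ of size at most $|P'|$ meets $N(P')$. Hence $P\subseteq P'$. Then $P'$ contains $W_j$, and by $(*)$ it is larger than both kept patches of $W_j$. So it contains both.

The $2t$ kept patches therefore form a laminar family in which every non-minimal member has at least two children. At least $t$ members are minimal. ∎

The next lemma combines the recursions behind $r$-divisions [Fre87] and linear Erdős–Pósa bounds [FST11].

**Lemma 3.** *There is a constant $r_0$ such that the following holds. Given a minor-free graph $H$, a set $R$, and integers $t\ge\max(|R|,1)$ and $r\ge r_0$, one can find in time $O^\star(2^{O(t)})$ either $t$ disjoint walls, or a set $Z$ of size $O(t/\sqrt r)$ such that every component $D$ of $H-Z$ satisfies $|D\cap R|+|N(D)|\le r$. The hidden constants do not depend on $r$.*

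*Proof.* Maintain a family of fewer than $t$ disjoint walls. Mark $R$ and one vertex of each wall. Recursively process induced subgraphs, starting with $H$, and stop at those with at most $r$ marked vertices. All neighbors of an unmarked vertex will lie in its subgraph.

Apply (F3) to a subgraph with $m>r$ marked vertices. At most $m$ of our walls meet it, since each such wall contains one of its marked vertices. If we obtain $m+1$ walls, we therefore enlarge the family by an exchange and restart.

Otherwise there is a separation of order at most $c\sqrt m$, for a constant $c$, with at most $2m/3$ marked vertices strictly on either side. Mark its separator, add it to $Z$, and recurse on both sides, each including the separator. Their numbers of marked vertices satisfy $m/3\le m_i<m$ and $m_1+m_2\le m+2c\sqrt m$.

For $r\ge r_0=4800c^2$, induction shows that a call with $m\ge r/3$ adds at most $10c(m/\sqrt{r/3}-\sqrt m)$ vertices to $Z$. Initially $m\le2t$. Each component $D$ of $H-Z$ lies in a final subgraph, where $D\cap R$ and $N(D)$ are marked. ∎

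Put $s=\max(a,r_0,2)$.

**Definition 1 (Moat).** A *moat* in $H$ is a partition $(V_0,\dots,V_4,R)$ of $V(H)$ and a forest $T\subseteq H$ such that:

1. there are no edges between $V_i$ and $V_j$ when $|i-j|\ge2$;
2. for $i\in\{1,2,3\}$ and every path $\Pi$ of $H-R$ from $V_{i-1}$ to $V_{i+1}$, the forest $T[V_i\cup R]$ contains $s+1$ disjoint paths from $V(\Pi)\cap V_i$ to $R$.

Its *zone* is $U=V_1\cup V_2\cup V_3$.

Moving vertices from the zone to $R$ preserves both conditions.

**Lemma 4 (Cutting a Moat).** *Let $H$ be a minor-free union of components of $G-Y$. Given a moat in $H$ and $\tau\ge\max(|R|,1)$, one can find in time $O^\star(2^{O(\tau)})$ one of the following:*

1. *$\tau$ disjoint heavy sets inside $U$;*
2. *a graph $G'\equiv_{V(G)\setminus U}G$, obtained by successively deleting edges on cycles inside $U$, and a set $Z$ with $R\subseteq Z\subseteq V(H)$ and $|Z|=O(\tau)$ that separates $V_0$ from $V_4$ in $G'-Y$.*

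*Proof.* Start with $G'=G$ and write $H'=G'[V(H)]$. We never delete an edge of $T$, so the moat persists. Apply Lemma 3 to $H'[V_2\cup R]$ and $R$, with $r=r_0$ and $t=(4a+3)\tau$.

Suppose it returns a set $Z_0$. Take $Z=Z_0\cup R$. A path from $V_0$ to $V_4$ avoiding $Z$ has a subpath from $V_1$ to $V_3$ with interior in $V_2$. That interior lies in one component $D$ of $H'[V_2\cup R]-Z_0$. Each of the $s+1$ paths from Definition 1 meets $(D\cap R)\cup N(D)$, which is impossible.

Suppose it returns walls. Discard those meeting $R$ and apply Lemma 2 in $H'$ to obtain $2\tau$ disjoint patches. At least $\tau$ avoid $R$. Such a patch $P$ meets $V_2$ and has $N_{H'}(P)\subseteq A\cup V_2$, where $A$ is its apex set.

We claim that $P\subseteq U$. Otherwise $P$ contains a path crossing $V_1$ or $V_3$. One of the corresponding $s+1$ paths to $R$ avoids $A$. It also avoids $V_2$, so it lies in $P$, a contradiction.

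If all these patches are heavy, return them. Otherwise take a light one and add its neighbors in $Y$ to $A$. Its flat wall is then flat in $G'-A$. Apply (F6), delete an edge of the cycle that is not in $T$, and repeat. ∎

To find moats, we need two large sets that are far apart. Let $H$ have a family of paths, called *steps*, that contains all vertices and edges and is closed under subpaths. The *step distance* between two vertices is the least number of steps forming a walk between them. We assume that it can be computed in polynomial time in every induced subgraph.

The next proof is the chopping argument of Klein, Plotkin and Rao [KPR93, FT03], used as in [Rab03]. See [DRSW26] for related results on region intersection graphs. Put $\epsilon_0=1/(10h)$.

**Lemma 5.** *Let $H$ be minor-free, $\mu$ a probability measure on $V(H)$, and $\rho\ge1$ an integer. Suppose that for each $x$ in the support, the vertices at step distance more than $27h\rho$ from $x$ have measure at least $1/10$. Then one can find in polynomial time two sets of measure at least $\epsilon_0$ at step distance more than $\rho$.*

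*Proof.* Let $N_0=V(H)$, and let $W$ initially be the support. We perform rounds $i=1,\dots,h$. Before round $i$, all $\rho$-balls around vertices of $W$ lie in $N_{i-1}$.

Vertices of $W$ in different components of $H[N_{i-1}]$ are at distance more than $\rho$. So we are done, by grouping components, unless one component $H_i$ contains all of $W$ but measure less than $\epsilon_0$. Restrict $W$ to $H_i$.

Let $f_i$ be the step distance within $H_i$ from an arbitrary root. Let $\alpha$ be least such that $\{v\in W:f_i(v)\le\alpha\}$ has measure at least $\epsilon_0$. If $\{v\in W:f_i(v)>\alpha+\rho\}$ also does, we are done. Otherwise restrict $W$ to $\alpha\le f_i\le\alpha+\rho$, and set
$$a_i=\alpha-\rho,\qquad N_i=\{v\in V(H_i):a_i\le f_i(v)\le a_i+3\rho\}.$$

After $h$ rounds, $\mu(W)\ge0.7$. Take a maximal subset of $W$ with pairwise distances greater than $26h\rho$. If it has fewer than $h$ elements, a ball of radius $26h\rho$ around one of them has measure at least $\epsilon_0$. The hypothesis supplies the second set.

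Otherwise let $x_1,\dots,x_h$ be such elements. We construct a $K_{h,h}$ minor, which contains a $K_h$ minor.

Every vertex of $H_i$ has a *descending path* to the root, on which $f_i$ never increases and each level takes one step. Indeed, follow the last step of a shortest walk backwards until $f_i$ drops, and repeat.

For each $j$ and for $i=h,\dots,1$, follow a descending path in $H_i$ while $f_i\ge a_i-6\rho-3$. Call this the $i$-th *ray* of $j$. The $h$-th ray starts at $x_j$. The $(i-1)$-st starts at a vertex of the $i$-th with $f_i=a_i-3\rho-2$. Each ray takes at most $13\rho$ steps, so the unions $B_j$ of the rays of $j$ are connected and disjoint.

The set $U_i=\{v\in V(H_i):f_i(v)<a_i-6\rho-3\}$ is nonempty, since otherwise all $x_j$ would be within $13h\rho$ of the root. In particular, the starting vertices above exist. The sets $U_i$ are connected, pairwise disjoint, and adjacent to every $B_j$.

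It remains to see that an $i$-th ray avoids each $U_{i'}$. For $i'\le i$ this follows from the definitions. The part of the ray in $N_i$ is an initial segment of at most $3\rho+1$ steps. For $i<h$ it therefore lies in $H_{i+1}$, and on it
$$a_{i+1}-6\rho-3\le f_{i+1}<a_{i+1}.$$
So it avoids $U_{i+1}$ and $N_{i+1}$, which together contain all $U_{i'}$ with $i'>i$. ∎

**Lemma 6 (Many Moats).** *Let $H$ be minor-free, $p\ge1$, and $\mu$ a probability measure with $\mu(v)\le1/15$ for all $v$. In time $O^\star(2^{O(p)})$ one can find sets $W_0,W_1$ of measure at least $\epsilon_0$ and a sequence of $p$ moats such that:*

1. *each moat has $|R|=O(p)$, $W_0\subseteq V_0\cup R$ and $W_1\subseteq V_4\cup R$;*
2. *for each moat, all earlier zones lie in its $V_0$ and all later zones in its $V_4$.*

*Proof.* Let $\rho=42p$ and apply (F4) with $q=81h(s+2)\rho+1$. For each $i$, compute a tree decomposition of width $O(q)$ of the contracted graph [RS95]. A centroid bag expands to a set $\Sigma_i$ such that every component of $H-\Sigma_i$ has measure at most $1/2$.

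The set $\Sigma_i$ consists of $O(q)$ parts, each a single vertex or a component of $H[Z_i]$. Let $T$ be the union of spanning trees of all parts, over all $i$. It is a forest because the $Z_i$ are disjoint. Choose a representative in each part. Let $y_v$ count how often $v$ is chosen, and let $Y=\{v:y_v>0\}$. Then $\sum_vy_v=O(p^2)$.

Form $\hat H$ by subdividing each edge $y_v$ times next to each endpoint $v$. The *star* of $v$ consists of $v$ and these subdivision vertices. The steps are the vertices and edges of $\hat H$, and the paths of $H-Y$ that meet at most $s$ of the sets $\Sigma_i$.

Consider a walk of $\ell$ steps between distinct vertices of $H$, and a path $\Pi$ of $H$ contained in it. We have $\sum_{v\in\Pi}y_v\le\ell$, and each $v$ lies in at most $y_v+1$ sets $\Sigma_i$. So $\Pi$ meets at most $(s+2)\ell$ of these sets.

Suppose the ball of radius $27h\rho$ around $x\in V(H)$ had measure above $9/10$. For each $i$, the vertices $v\ne x$ of the ball for which $\Sigma_i$ meets all $x$–$v$ paths would have measure at least $9/10-1/2-1/15=1/3$. Some $v$ would have this property for $q/3$ indices, contradicting the choice of $q$. Lemma 5 therefore gives $W_0,W_1\subseteq V(H)$. Let $\varphi$ be the step distance from $W_0$.

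Divide the levels $1,\dots,\rho$ into $2p$ windows $[\theta+1,\theta+21]$. For each window, let $R$ consist of the $v\in Y$ whose star meets it. Among the other vertices of $H$, put those with $\varphi\le\theta$ in $V_0$ and those with $\varphi>\theta+21$ in $V_4$. The three blocks of seven levels give $V_1,V_2,V_3$.

Zones avoid $Y$, and the star of a vertex in $Y\setminus R$ lies wholly on one side of the window. This gives Condition 1 of Definition 1 and all stated inclusions. The star of $v$ meets at most $2y_v+1$ levels, so at least $p$ windows have $|R|=O(p)$.

For Condition 2, let $j$ be the middle level of $V_i$. A crossing path has a subpath in $H-Y$ from level $j-1$ to level $j+1$ that stays within these levels. It is not a step, so it meets $s+1$ sets $\Sigma_{i'}$, each at a vertex of $Z_{i'}$. From each such vertex, follow $T$ to a nearest vertex of $Y$.

These paths lie in different sets $Z_{i'}$, so they are disjoint. Without its last vertex, each is a step, and hence lies in levels $j-2,\dots,j+2$. The star of the last vertex thus meets the window, and that vertex is in $R$. ∎

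## 4 Probabilistic Reduction

The graph $G-S$ is sparse in the sense of (F1), but $G$ need not be. We show that any dense structure in $G$ lets us sample vertices of $S$ at very small cost.

A *$t$-witness* is a set $Y$ with $|Y|\le ht$ and a family $\mathcal D$ of disjoint connected sets outside $Y$, such that $|E(G[Y])|$ plus the variety of $\mathcal D$ exceeds $\kappa t$.

**Lemma 7.** *For every $\delta>0$ there are $\Delta,\kappa$ and a polynomial-time algorithm with the following property. Given a $t$-witness, it aborts or samples a nonempty set $F$. For every solution $S$ with $|S|\le t$,*
$$\mathbb E\big[\mathbf 1_{F\subseteq S}\,2^{\delta|F|}\big]\ge1,$$
*where an abort contributes zero.*

*Proof.* Let $\mathcal N$ be the family of distinct sets among the edges of $G[Y]$ and the $Y$-neighborhoods of light members of $\mathcal D$. The *trace* of a set is its part outside $S$. At most $t$ members of $\mathcal D$ meet $S$. So by (F1) there is $c=c(h)$ such that $\mathcal N$ has at most $ct$ traces, and at most $ct$ members of $\mathcal D$ have $h$ or more neighbors in $Y\setminus S$.

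Choose $\Delta$ with $1-2h/\Delta\ge2^{-\delta}$. If at least $c\Delta t$ members of $\mathcal D$ are heavy, output a random $Y$-neighbor of a random heavy member. It lies in $S$ with probability at least $1-1/\Delta-h/\Delta\ge2^{-\delta}$.

Otherwise $|\mathcal N|\ge(\kappa-c\Delta)t/2$. Let $q$ be a large constant. Choose a uniformly random subset $Z$ of a random member of $\mathcal N$. Then choose $q$ distinct random members containing $Z$, aborting if there are fewer. Let $F$ be their union minus $Z$. Members have size less than $\Delta$, so $|F|\ge q^{1/\Delta}-1$.

Put $\gamma=1/(q2^{\Delta+3})$. Let $p_i$ be the fraction of members whose trace has size at least $i$. Since $p_0=1$ and $p_\Delta=0$, there is $i<\Delta$ with $p_i\ge\gamma^i$ and $p_{i+1}<\gamma^{i+1}$.

For an $i$-set $Z\subseteq Y\setminus S$, let $n(Z)$ count the members containing $Z$, and $n'(Z)$ those whose trace strictly contains $Z$. Then
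$$\sum_Zn(Z)\ge\gamma^i|\mathcal N|,\qquad\sum_Zn'(Z)\le2^\Delta\gamma^{i+1}|\mathcal N|.$$
Call $Z$ *good* if $n(Z)\ge q$ and $n'(Z)\le n(Z)/(2q)$. At most $2^\Delta ct$ of these sets $Z$ have $n(Z)>0$. For large $\kappa$, the sets that are not good thus contribute at most
$$q2^\Delta ct+2q\,2^\Delta\gamma^{i+1}|\mathcal N|\le\gamma^i|\mathcal N|/2$$
to the first sum.

We pick each $Z$ with probability at least $n(Z)/(2^\Delta|\mathcal N|)$. Given a good $Z$, we have $F\subseteq S$ with probability at least $1/2$. Hence $\Pr[F\subseteq S]\ge\gamma^\Delta/2^{\Delta+2}$. This is inverse polynomial in $q$, so for large $q$ the factor $2^{\delta(q^{1/\Delta}-1)}$ compensates for it. ∎

**Reduction 1 (P).** *When a $t$-witness is found in a subgraph of $G$, sample $F$ by Lemma 7, delete it from $G$, and restart.*

Fix a solution $S$ with $|S|\le t$. By induction on $|S|$, with probability at least $2^{-\delta|S|}$ repeated use of the reduction never aborts and deletes only vertices of $S$.

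When no witness turns up, we obtain a useful spanning tree. Let $\Psi(G,B)$ be $|E(G[B])|$ plus the sum of $|N(D)|$ over one component $D$ of $G-B$ from each similarity class.

**Lemma 8.** *Let $G-B$ be minor-free and $t\ge\max(|B|,1)$. In polynomial time one can find either a $t$-witness, or a set $Y\supseteq B$ and a tree $T$ on the vertices of $H=G-Y$ such that:*

1. *$G[Y]$ has $O(t)$ vertices and edges;*
2. *every edge of $T$ outside $H$ is a bridge of $H\cup T$;*
3. *$T$ is partitioned into $O(t)$ subtrees, called pieces, each with $O(1)$ neighbors in $Y$ and adjacent in $T$ to $O(1)$ other pieces.*

*In the second case, $\Psi(G,B)=O(t)$.*

*Proof.* **Choosing $Y$.** Start with $Y=B$. A *full component* of $Z\subseteq V(H)$ is a component $D$ of $H-Z$ with $N_H(D)=Z$. Move $Z$ to $Y$ in either of two cases:

- $1\le|Z|<h$ and its full components have variety at least $\kappa+2$;
- $Z$ is a single vertex with at least $\kappa+2$ neighbors in $Y$.

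Consider $|E(G[Y])|$ plus the variety of the components of $H$. A move destroys one component and creates at least $\kappa+2$ edges or new classes. The classes are new because they are adjacent to $Z$. After $t$ moves we have a witness. So assume that no move applies and that this quantity is at most $\kappa t$.

**Choosing a forest.** Take a depth-first search forest of $H$. For a non-root $v$, let $D_v$ be its subtree. The set $N_H(D_v)$ consists of proper ancestors of $v$ and includes its parent.

A nonempty set $W$ contains only $O(|W|)$ distinct sets $N_H(D_v)$. For those $D_v$ that avoid $W$, this is (F1). If $D_v$ meets $W$, take a vertex $w\in W\cap D_v$ closest to $v$. The parent of $v$ is the nearest proper ancestor of $w$ in $W$, so $w$ determines $v$.

By Hall's theorem, we can assign each distinct set $N_H(D_v)$ to one of its elements, with $O(1)$ sets assigned to each vertex. For each non-root $v$, draw an arc from $v$ to its parent. Draw another from the vertex assigned $N_H(D_v)$ to one of its neighbors in $D_v$. By induction on depth, every $v$ is reachable from its root: enter $D_v$ from an ancestor and follow parent arcs. Let $T$ be a spanning out-forest of this digraph with the same roots.

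Consider a vertex $u$ and a set $Z$ assigned to it. The corresponding arcs enter distinct full components of $Z$. If $|Z|\ge h$, there are fewer than $h$ of them, since $K_{h,h}$ is excluded. Otherwise, fewer than $h$ of the corresponding child subtrees of $T$ meet $Z$, and each other one stays in its full component. These components have variety less than $\kappa+2$.

Consequently, all but $O(1)$ child subtrees of $u$ are light and have $O(1)$ neighbors in $Y$ altogether. Also $u$ itself has $O(1)$ neighbors in $Y$.

**Forming pieces.** Process $T$ bottom-up. At $u$, unite $u$ with the sets passed up by its children. Declare the result a piece if it is heavy, if two or more pieces hang directly below it, or if $u$ is a root. Otherwise pass it up. Each piece has $O(1)$ neighbors in $Y$ and $O(1)$ child pieces.

If more than $\kappa t$ pieces are heavy, we have a witness. Otherwise the heavy components of $H$ contain $O(t)$ pieces, since their leaf pieces are heavy and each light non-root piece has at least two children.

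Each light component is a single piece. Join the roots of all components by a path of new edges, listing similar components consecutively. Merge each class of light components into one piece. This proves 1–3.

**Bounding $\Psi$.** Each incidence between $y\in B$ and a class of components of $G-B$ comes from an edge $yv$. Charge it to this edge if $v\in Y$, and otherwise to the pair formed by $y$ and the piece of $v$. A piece lies in one component of $G-B$ or consists of similar such components. So nothing is charged twice. ∎

## 5 $O^\star(2^{O(k)})$ Time Algorithm

We first show that the solutions of one graph can be represented within a few sparse graphs.

**Lemma 9 (Hosts).** *Let $G-B$ be minor-free, $t\ge\max(|B|,1)$, and $\mathcal S$ a family of solutions of size at most $t$. A randomized algorithm running in time $O^\star(|\mathcal S|^22^{O(t)})$ outputs a graph $Q$ containing $B$, with $O(t)$ vertices and edges. For some $S\in\mathcal S$ it also outputs a subgraph $J_S\subseteq Q$ with*
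$$V(J_S)\cap B=B\setminus S,\qquad J_S\equiv_{B\setminus S}G-S.$$
*Each $S\in\mathcal S$ receives a subgraph with probability at least $2^{-2\delta t}$.*

*Proof.* Apply Lemma 8 and Reduction 1 until we obtain $Y$ and $T$. Keep the solutions containing all deleted vertices, so that each is kept with probability at least $2^{-\delta t}$. Work in the remaining graph. Deleted vertices of $B$ are added to $Q$ as isolated vertices at the end.

For each kept $S$ we construct a host $Q_S$ with a suitable subgraph. We then show that at most $2^{\delta t}$ hosts occur, up to isomorphisms fixing $Y$. Such isomorphisms can be tested in time $2^{O(t)}$ [BL83], so choosing a random isomorphism class proves the lemma.

**Thinning.** Fix $S$ and a large constant $r$. Start with $G'=G$, and let $H'=(G'-Y)\cup T$, which is minor-free. Let $R$ contain one vertex of each piece. Apply Lemma 3 to $H'$, asking for $(2a+1)(|Y|+1)+t+|R|$ walls.

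Walls contain no bridges, and at most $t$ of them meet $S$. So if walls are returned, Lemma 2 gives a patch in $G'-S$ that avoids $Y$. Use (F6) to delete an edge outside $T$, and repeat.

At the end, $G'-S\equiv_{Y\setminus S}G-S$, and we have a set $Z$ of size $z=O(t/\sqrt r)$. Each component $D$ of $H'-Z$ has at most $r$ neighbors in $H'$. It also meets at most $r$ pieces, because every piece it meets intersects $(D\cap R)\cup N_{H'}(D)$.

**The host.** Call a piece *cut* if it meets $Z$. Removing the cut pieces splits $T$ into $O(z+1)$ subtrees, called *segments*. Each segment lies in one component of $H'-Z$.

Define a hypergraph whose elements are the segments and the vertices of $Z$. Every vertex and edge of $H'[Z]$ is a hyperedge. Every component $D$ gives a hyperedge consisting of $N_{H'}(D)$ and the segments in $D$. By (F1) there are $O(z+1)$ distinct hyperedges.

The *ports* of a hyperedge are its vertices in $Z$, together with the $Y$-neighbors of their pieces and of its segments. There are $O(r)$ ports, and they include all neighbors in $G'$ of the corresponding components.

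Let $Q_S$ consist of $G[Y]$ and, for each hyperedge, a clique on its ports and $O_r(1)$ new vertices. For each hyperedge, take the subgraph of $G'-S$ induced by its ports and components, and replace it by a bounded graph that is equivalent on the undeleted ports. This gives $J_S\subseteq Q_S$.

**Counting hosts.** If $z=0$ the host is unique. Otherwise it is determined by the hypergraph and the map sending each element to its cut piece or segment. First specify the cut pieces, in $2^{O(t\log r/\sqrt r)}$ ways. Contracting cut pieces and segments turns $T$ into a known tree $\mathcal T$ with $O(z)$ nodes and maximum degree $O(r)$.

The incidence graph of the hypergraph is obtained from a minor of $H'$ by subdividing edges and adding pendant vertices. It is therefore minor-free. By (F2) there are $2^{O(z)}$ possibilities for it, including the kinds of its vertices.

Two vertices of $Z$ that are consecutive on a path of $T$ lie in a common hyperedge. Moreover, any two adjacent nodes of $\mathcal T$ have elements in a common hyperedge. Indeed, the edge of $T$ between them lies inside $Z$ or inside some $D\cup N_{H'}(D)$, and a cut piece meeting $D$ also meets $N_{H'}(D)$.

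Thus $O(z)$ pairs, each inside a hyperedge and labeled "same node" or "adjacent nodes", determine the map to an unlabeled copy of $\mathcal T$. There are $r^{O(z)}$ choices for these pairs, and $r^{O(z)}$ isomorphisms from that copy to $\mathcal T$.

Altogether there are $2^{O(t\log r/\sqrt r)}$ hosts, with a hidden constant independent of $r$. This is at most $2^{\delta t}$ for large $r$. ∎

A solution $S'$ *represents* $S$ on $B$ if $|S'|\le|S|$, $S'\cap B=S\cap B$, and $G-S'\equiv_{B\setminus S}G-S$.

Lemma 9 lets us *prune* any family to $O^\star(2^{O(t)})$ solutions representing all its members. Run the lemma $\lceil2^{2\delta t}\rceil(n+1)$ times. With probability at least $1/2$ every member receives a subgraph; otherwise start again. Keep a smallest solution for each run and each subgraph of its host.

**Lemma 10.** *Let $G-B$ be minor-free, $t\ge|B|$, and $N\subseteq V(G)$. In expected time $O^\star(2^{O(t)})$ one can compute a family of solutions avoiding $N$ that represents, on $B$, every solution of size at most $t$ avoiding $N$.*

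*Proof.* We may assume that $t$ exceeds any given constant. Try all choices of $S\cap B$ and delete those vertices. Let $X$ be the rest of $B$, and add $X$ to $N$. Then call the following procedure with $B=X$ and $j=t$. The set $X$ stays fixed, and the constant $b$ is chosen below.

> **Algorithm 1: Table$(G,B,N,j)$**
>
> **Output:** representatives on $B$ for the solutions of size at most $j$ avoiding $N$.
>
> 1. Let $H=G-X$. If $|V(H)|\le bt$, enumerate all such solutions and return them.
> 2. Let $W=B\setminus X$ if $|B\setminus X|>bt$, and $W=V(H)$ otherwise.
> 3. Apply Lemma 6 with $p=2t+2$ and the uniform measure on $W$. Keep $t+2$ moats with $|B\cap U|\le t$, in order. In each, move $B\cap U$ to $R$.
> 4. For each $0\le i\le j/2$, do the following for moats $i+1$ and $t+2-i$.
>    - Apply Lemma 4 with $Y=X$ and $\tau=|R|+c_0(t+1)+1$. Skip the moat if heavy sets are returned.
>    - Let $G_1$ be induced in $G'$ by $X\cup Z$ and the components of $G'-X-Z$ meeting $V_0$. Let $G_2$ be induced by $X\cup Z$ and the other components.
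>    - For $\ell=1,2$, call Table$(G_\ell,(B\cap V(G_\ell))\cup Z,N\cup U,j-i)$.
>    - Collect all unions of two returned solutions, one per side, that agree on $Z$.
> 5. Keep the collected solutions of $G$ of size at most $j$, prune them, and return.

**Correctness.** Let $S$ be a solution to be represented. Choose the least $i$ such that $S$ avoids the zone $U$ of moat $i+1$ or moat $t+2-i$. Then $S$ meets the first $i$ and the last $i$ zones. Hence $2i\le j$, and each side contains at most $j-i$ vertices of $S$.

The moat is not skipped, by (F1) applied to $G-S$. Representatives of the two restrictions of $S$ combine into a set $S'$ that avoids $U$ and represents $S$ in $G'$. Since $G'\equiv_{V(G)\setminus U}G$, it also represents $S$ in $G$.

**Running time.** We have $|Z|\le ct$ for a constant $c$ independent of $b$. Set $b=\max(15,2c/\epsilon_0)$. Each side contains at most $(1-\epsilon_0)|W|$ vertices of $W\setminus Z$.

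If $W=B\setminus X$, the boundary therefore shrinks by at least $ct$. Otherwise it grows by at most $ct$, and $|V(H)|$ shrinks by a factor $1-\epsilon_0/2$. Thus $|B\setminus X|\le(b+c)t\le t^2$ throughout, which justifies Step 3. Also, the depth is $O(\log n)$.

A call makes at most four calls for each budget decrease $i$, and decreases along a branch sum to at most $t$. The number of calls at depth $\ell$ is thus at most
$$2^t\Big(4\sum_{i\ge0}2^{-i}\Big)^\ell=2^t8^\ell.$$
Each call takes expected time $O^\star(2^{O(t)})$. ∎

With iterative compression, Lemma 10 already solves $\mathcal C$-Deletion in time $O^\star(2^{O(k)})$.

## 6 Improving the Base to $1+\epsilon$

We now apply Lemma 10 only to regions whose parameter is a small fraction of $k$. Throughout this section, $k$ exceeds a sufficiently large constant; smaller values are handled by brute force.

**Lemma 11 (Splitting).** *Fix $\beta>0$. Given $G$ and $X$ with $|X|\le k+1$ and $G-X$ minor-free, one can find in time $O^\star(2^{\beta k})$ either a $2k$-witness in a subgraph of $G$, or a list of $n^{O(1)}$ triples $(G',Y,N)$ such that:*

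1. *$G'$ is a spanning subgraph of $G$ with $G'\equiv_{V(G)\setminus N}G$;*
2. *$X\subseteq Y$, $|Y|\le2k$, and $\Psi(G',Y)\le ck$, where $c$ does not depend on $\beta$;*
3. *for every solution $S$ with $|S|\le k$, there is a triple in which $S\cap N=\emptyset$ and every component $D$ of $G'-Y$ has $|N(D)|\le\beta k$ and $|D\cap S|\le\beta k$.*

*Proof.* We describe guesses, all of which are enumerated. If any branch finds a witness, we return it. Start with $(G,X,\emptyset)$. At each stage apply Lemma 8 with $t=2k$, so that we may assume $\Psi(G',Y)\le ck$. Let $\epsilon_1=\epsilon_0/2$ and $p=\lfloor k/c'\rfloor$, for a large constant $c'$.

**One split.** Let $D$ be a component of $G'-Y$, and let $\nu$ be a probability measure on $D$, unknown to the algorithm. We show that one of $n^{O(1)}$ guesses splits $D$ into components of $\nu$-measure at most $1-\epsilon_1$. It adds $O(p)$ vertices to $Y$ and keeps $N$ disjoint from $S$.

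We use multiplicative weights, starting with the uniform measure $\mu$ on $D$. If some $v$ has $\mu(v)>1/15$, put $W_0=W_1=\{v\}$. Otherwise obtain $W_0,W_1$ and $p$ moats from Lemma 6. Guess whether some $W_i$ has $\nu(W_i)<\epsilon_1$. If so, halve $\mu$ on it, normalize, and repeat.

The relative entropy $\sum_v\nu(v)\ln(\nu(v)/\mu(v))$ is nonnegative and starts at no more than $\ln n$. Each repetition changes it by at most
$$\epsilon_1\ln2+\ln(1-\epsilon_0/2)<-\epsilon_0/7.$$
After $O(\log n)$ guesses with three options each, both sets therefore have $\nu$-measure at least $\epsilon_1$.

In the single-vertex case, add $v$ to $Y$. Otherwise, for every moat and every set of at most $2k/p$ vertices of its zone, move this set to $R$ and apply Lemma 4 with $\tau=|R|+p$.

If at least $p/2$ moats return heavy sets in some run, we have $p^2/2>2\kappa k$ disjoint heavy sets, which form a witness. On the other hand, at least $p/2$ zones contain at most $2k/p$ vertices of $S$. So if there is no witness, some run moves all vertices of $S$ out of its zone and returns a separator $Z$. Guess that run, take its graph, add $Z$ to $Y$, and add its zone to $N$. Each new component misses $W_0$ or $W_1$, as required.

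**The number of splits.** While some component $D$ violates Condition 3, guess it and split it.

If $|D\cap S|>\beta k$, take $\nu$ uniform on $D\cap S$. The sum of $|D\cap S|^2$ over all components is at most $k^2$ and never increases. Such a split decreases it by at least $\epsilon_1\beta^2k^2$.

Otherwise $|N(D)|>\beta k$. For each $y\in N(D)$ choose one edge to $D$, and let $\nu$ be the distribution of the endpoints in $D$. Put $\theta=(1-\epsilon_1)\beta k$. Let $\Psi_\theta$ be $\Psi(G',Y)$ with the contribution of each class capped at $\theta$.

Only edges on cycles are deleted, so $D$ stays connected until the separator is removed. Every new component thus has a neighbor in the separator, and its class is new. Edges to the old set $Y$ are retained. It follows that no split decreases $\Psi_\theta$.

In the present split, $D$ contributed $\theta$. Each chosen edge now lies in $G'[Y]$ or enters a new class. If every class receives fewer than $\theta$ of them, the new contribution is at least $\beta k$. Otherwise one class, necessarily a single heavy component, contributes $\theta$. The other chosen edges then contribute at least $\min(\theta,\epsilon_1|N(D)|)\ge\epsilon_1\beta k$. Either way, $\Psi_\theta\le ck$ increases by at least $\epsilon_1\beta k$.

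The number of splits is thus bounded by a constant independent of $c'$, and we enumerate only that many. For large $c'$, we have $|Y|\le2k$ and the stated running time. ∎

The following lemma combines the regions. We prove it in Section 7.

**Lemma 12 (Assembly).** *Let $d$ be a sufficiently large power of two and $L=2^d$. Let $Q_1,\dots,Q_L$ be graphs, possibly sharing vertices, each with at most $m$ vertices and $m$ edges. Given a list of subgraphs of each $Q_i$, we seek one $J_i$ from each list such that $\bigcup_iJ_i\in\mathcal C$ and*
$$V(J_i)\cap V(Q_j)=V(J_j)\cap V(Q_i)\quad\text{for all }i,j.$$
*Such a choice, if it exists, can be found with high probability in expected time $O_d(1)\cdot2^{O(Lm\log d/d^{1/200})}$. The constant in the exponent is absolute.*

*Proof of Theorem 1.* By iterative compression, we may assume a solution $X$ of size at most $k+1$ is known. Fix a solution $S$ of size at most $k$. Let $L=2^d$ be a constant chosen last. One trial proceeds as follows.

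**Step 1: splitting.** Apply Lemma 11 and Reduction 1, with $\delta=\epsilon$ and $\beta=1/L$, until we obtain a list of triples. With probability at least $2^{-\epsilon k}$, only vertices of $S$ are deleted. Let $k'$ be the remaining budget, and let $G$ and $S$ denote what remains. Perform the next steps for every triple. We analyze the one that satisfies Condition 3 for $S$.

**Step 2: regions.** List the vertices of $Y$, the edges of $G'[Y]$, and the components of $G'-Y$, with similar components consecutive. Give each vertex and edge weight $2$. Give a component $D$ weight $|D\cap S|$, plus $|N(D)|$ if it is first in its class. The total weight is $O(k)$, and each weight is at most $2k/L$.

Try all divisions of the list into $L$ intervals. In one of them, each interval has weight $O(k/L)$. Let $G_i$ be the union of the items in interval $i$, each component taken with its edges to $Y$. Put $B_i=V(G_i)\cap Y$. Then
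$$|B_i|\le t\quad\text{and}\quad|S\cap V(G_i)|\le t,\qquad t=\lfloor Ck/L\rfloor,$$
for a constant $C$ independent of $L$. Charge each vertex to the first $G_i$ containing it, and try all distributions of the budget $k'$ among the regions.

**Step 3: hosts.** Apply Lemma 10 to each $(G_i,B_i,N,t)$. Discard the solutions whose size exceeds $t$ or whose charged size exceeds the region's budget. Apply Lemma 9 to the rest with $\delta=\epsilon/C$. This gives hosts $Q_i$ and lists of subgraphs. Make the hosts disjoint outside $Y$.

With probability at least $2^{-2\epsilon Lt/C}\ge2^{-2\epsilon k}$, a representative of $S\cap V(G_i)$ receives a subgraph for every $i$.

**Step 4: assembly.** Apply Lemma 12. The subgraphs just described form a valid choice, since they arise from $G'-S$ by equivalent replacements. Conversely, a valid choice gives a solution of $G'$ of size at most $k'$ that avoids $N$. This is also a solution of $G$.

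The hosts have size $m=O(k/L)$, with a constant independent of $L$. One trial therefore takes expected time
$$O^\star\Big(2^{O(k/L)}+2^{O(k\log d/d^{1/200})}\Big),$$
which is $O^\star(2^{\epsilon k})$ for large $d$. It succeeds with probability $\Omega(2^{-3\epsilon k})$. Repeating trials and cutting off long runs by Markov's inequality gives time $O^\star(2^{4\epsilon k})$. Rescaling $\epsilon$ completes the proof. ∎

## 7 Tensor Networks and Equality Constraints

A *tensor network* is a multigraph whose edges are called *wires*. A wire of *weight* $w$ carries a $w$-bit string. Each node has a table of rational numbers, indexed by the strings on its wires. The *value* of the network is the sum, over all assignments of strings, of the product of the table entries. All our entries have bit length polynomial in the weights.

### 7.1 Evaluating a Network

The following identity adapts the construction in [Hru24].

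**Lemma 13.** *Let $w\ge42$ be divisible by $6$. For $w$-bit indices there is an identity*
$$[x=x'][y=y']=\sum_zg_1(x,y,z)\,g_2(x',y',z)+\sum_zg_3(x,y',z)\,g_4(x',y,z),$$
*where $z$ has $11w/6$ bits. The tables can be computed in time $2^{O(w)}$.*

*Proof.* Let $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Define
$$\gamma_i=\sigma_3^{\otimes(i-1)}\otimes\sigma_1\otimes I^{\otimes(w-i)}\quad(1\le i\le w),\qquad\gamma_{w+1}=\sigma_3^{\otimes w}.$$
These $2^w\times2^w$ matrices anticommute and square to $I$.

Identify $x$ with an even-weight vector in $\{0,1\}^{w+1}$, and let $P_x$ be the ordered product of the $\gamma_i$ with $x_i=1$. Put $M=P_x^{-1}P_{x'}=\pm P_{x\oplus x'}$, and let $\ell$ be the Hamming distance between $x$ and $x'$. With $p(\ell)=\prod_{i=1}^{\lfloor(w+1)/4\rfloor}(1-\ell/(4i))$, we have
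$$[x=x']\,I=\tfrac12p(\ell)M+\tfrac12p(\ell)M^{-1}.$$
Indeed, if $\ell\equiv2\pmod4$ then $M^{-1}=-M$, and if $\ell$ is a positive multiple of $4$ then $p(\ell)=0$.

For fixed $x'$, the distance $\ell$ is affine in $x$. So $p(\ell)=\sum_Ac_A(x')\prod_{i\in A}x_i$, summed over sets $A$ of size at most $(w+1)/4$. There are at most $2^{0.812(w+1)}\le2^{5w/6}$ such sets.

Now take the $(y,y')$ entry. Expand $M=P_x^{-1}P_{x'}$ and $M^{-1}=P_{x'}^{-1}P_x$ over their inner index. Let $z$ consist of that index and $A$. ∎

**Lemma 14.** *Let $d$ be a sufficiently large power of two and $L=2^d$. A network with $L$ nodes, each incident with total weight at most $\lambda$, can be evaluated in time $O_d(1)\cdot2^{O(L\lambda/d^{0.01})}$.*

*Proof.* Assume that $\lambda$ is large in terms of $d$. Place the nodes at the *positions* $\{0,1\}^d$. Split each wire into $L$ nearly equal wires and route one through each position, as in [VB81]. After padding and merging, there is one node per position and one wire per pair, all of the same weight $w=O(\lambda/L)$. Put $W=L^2w$ and $J=\lfloor(\log d)/4\rfloor$. We may take $w$ to be a multiple of $42\cdot6^J$.

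The *direction* of a wire is the set of coordinates in which its ends differ. Its *cost* is its weight times the size of its direction. The initial total cost is at most $dW$. We will write the network as a sum of $O_d(1)$ networks of much smaller cost.

**Shortening two wires.** Consider two wires of equal weight $w'$ and direction $I$. Suppose they start at $u$ and $u\oplus A$, where $A\subseteq I$ and $|I|/3\le|A|\le2|I|/3$. They are the diagonals of a rectangle with side directions $A$ and $I\setminus A$.

Apply Lemma 13, placing each new node at one of the two ends it joins, so that the two nodes lie on a side of the rectangle. One term has two wires of weight $w'$ in direction $A$ and one of weight $11w'/6$ in direction $I\setminus A$. The other term exchanges the directions. Both also have two wires of empty direction.

In either term, the cost is at most $35/36$ of its previous value. We split the three wires of nonempty direction into wires of weight $w'/6$.

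**Rounds.** Initially all wires are *active*. We perform rounds $j=0,\dots,J-1$, separately in each term. Put $M_j=d^{3^j}$. First retire all active wires with $|I|<\sqrt d$.

For each other direction $I$, choose a subspace of $\mathbb F_2^I/\langle\mathbf 1\rangle$ of size $M_j$ whose nonzero elements $\{A,I\setminus A\}$ are all balanced as above. At most $2^{0.92|I|}$ elements are unbalanced, and $\log M_j\le d^{0.4}\log d$. So a basis can be chosen greedily.

The cosets of this subspace divide the $L/2$ pairs of positions with direction $I$ into groups of size $M_j$. Within each group, match active wires on different pairs until the unmatched wires all lie on one pair. Retire those, and shorten the matched wires. The new wires of nonempty direction are active in the next round.

**Cost.** Let $\omega_I$ be the largest active weight on a pair of direction $I$, and let $\omega=\sum_I\omega_I$. Initially $\omega\le Lw$. In round $j$, direction $I$ produces fewer than $2M_j$ directions. Each new pair belongs to one rectangle for $I$, so it receives weight at most $2\omega_I$ from $I$.

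Hence $\omega$ grows by a factor of at most $4M_j$. By induction, $\omega\le LwM_j/d$ before round $j$. The unmatched wires of that round thus have total weight at most $L\omega/M_j\le W/d$, and cost at most $W$.

The total weight of wires of nonempty direction at most doubles per round. So the wires retired for being short cost at most $2^JW\sqrt d$. The final cost is at most
$$JW+d^{3/4}W+(35/36)^JdW=O(d^{0.9899}W).$$

**Evaluation.** In each term, choose the $2\log d$ coordinates crossed by the least weight. The wires crossing them have total weight $O(W/d^{0.01})$. Enumerate their strings.

The remaining network falls into subcubes of $L/d^2$ positions. The active weight at a position at most triples per round, so all wires touching one position have total weight at most $3^{J+1}Lw\le dLw$. Each subcube thus contains weight at most $W/d$, and we evaluate it by brute force. ∎

### 7.2 Equality Constraints: Proof of Lemma 1

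Assume that $\lambda$ is large in terms of $d$. Give each distinct function value an independent random infinite bit string. We will use only its first $3L\lambda$ bits.

For a tuple $x$ and a pair $e=\{i,j\}$, let $\ell_e(x)=0$ if $f_{ij}(x_i)=f_{ji}(x_j)$. Otherwise let $\ell_e(x)$ be the first position at which the two strings differ. Expanding $[\ell_e=0]=1-\sum_{\ell\ge1}[\ell_e=\ell]$, the number of valid tuples is
$$\sum_{E\subseteq\binom{[L]}2}(-1)^{|E|}\sum_{(b_e)\in\mathbb Z_{\ge1}^E}\ \sum_x\ \prod_{e\in E}[\ell_e(x)=b_e].\tag{1}$$

Choose the random strings separately for each pair $e$. For fixed $x$, the variables $\ell_e(x)$ are then independent and satisfy $\mathbb E[2^{\ell_e/2}]<3$. By Markov's inequality and a union bound, some $x$ has $\sum_e\ell_e(x)>3L\lambda$ with probability at most
$$2^{L\lambda}\,3^{L^2}\,2^{-3L\lambda/2}\le2^{-\lambda}.$$
We may therefore restrict (1) to $\sum_eb_e\le3L\lambda$. This leaves $\lambda^{O_d(1)}$ choices of $E$ and $(b_e)$.

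For each choice, the sum over $x$ is a tensor network on $L$ nodes. The wire $e=\{i,j\}$, with $i<j$, carries the first $b_e$ bits of the string of $f_{ij}(x_i)$. Node $j$ checks that its own string first differs at the last of these bits. Each table counts the entries of its list consistent with the incident wires.

Put $\rho=d^{1/200}$. At most $6L/\rho$ nodes have incident weight above $\rho\lambda$. Enumerate their list entries, which turns their wires into conditions on single nodes. Lemma 14 evaluates the rest. The time per choice is
$$2^{6L\lambda/\rho}\cdot O_d(1)\cdot2^{O(L\rho\lambda/d^{0.01})}=O_d(1)\cdot2^{O(L\lambda/\rho)}.$$
This counts the valid tuples. Repeatedly halving the lists finds one. ∎

### 7.3 Assembling the Regions: Proof of Lemma 12

The union $J=\bigcup_iJ_i$ has a small separator, after whose removal we can distribute its components among $L$ parties for checking. Naming each vertex of a component would cost $d$ bits, which is too much for Lemma 1. We instead build connected clusters by repeated merging, at a cost of $O(\log d)$ bits per vertex. Assume that $m$ is large in terms of $d$.

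**Atoms.** For each $i$, create an *atom* for every vertex of $Q_i$ and every incident vertex–edge pair of $Q_i$. Party $i$ *owns* these at most $3m$ atoms. The *state* of an atom records whether its vertex and its edge, if any, belong to $J_i$.

A valid $J$ has treewidth $O(\sqrt{Lm})$ by (F3). So there is a set $\Sigma\subseteq V(J)$ of size $O_d(\sqrt m)$ such that the vertices of each component of $J-\Sigma$ have at most $3m$ atoms in total. Guess $\Sigma$.

*Link* the two atoms of each edge of each $Q_i$. For each vertex outside $\Sigma$, link all its atoms along a path. The links form a fixed graph of maximum degree three. A link is *active* if its edge or vertex is present, which can be read from the state of either end. For the intended choice, each component of active links has at most $6m$ atoms.

A set of atoms with states that is closed under active links *describes* a graph: take its present vertices and edges, and add $\Sigma$. If this graph is in $\mathcal C$, repeated use of Lemma 9 with $\mathcal S=\{\emptyset\}$ and $\delta=1$ finds a $\Sigma$-equivalent graph with $O(|\Sigma|+1)$ vertices and edges. We compute this *summary* once for each graph that arises below.

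Guess summaries $R_1,\dots,R_L$ whose gluing along $\Sigma$ is in $\mathcal C$. Together with $\Sigma$, there are $2^{o(m)}$ guesses.

**Records.** A *cluster* is a set of atoms connected by links, with a state for each atom and a distinguished root atom. Its owner is the owner of its root. There are two kinds of *records*, both of size $|C|$.

- A *merge* $(C;C_1,C_2)$ says that the cluster $C$ is the disjoint union of the clusters $C_1,C_2$, with the same states. It *concerns* their owners.
- A *delivery* $(C,j)$ sends the cluster $C$ to party $j$. It concerns $j$ and the owner of $C$. We require that $j$ owns $C$ or that $|C|\ge d$.

An entry of $\mathcal X_i$ consists of a listed subgraph $J_i$ and a set of records concerning $i$. Their total size is at most $cm\log d$, for a large absolute constant $c$. We require the following.

1. Every cluster owned by $i$ that occurs in these records is a single atom with the state given by $J_i$, or is the result of one of these merges.
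2. Every atom of $i$, and every merge result owned by $i$, is an input of one of these merges or is delivered by one of these records.
3. The atoms delivered to $i$ have consistent states, are closed under active links, and describe a graph in $\mathcal C$ with summary $R_i$.

Parties $i$ and $j$ must list the same records concerning both, and must keep the same vertices of $V(Q_i)\cap V(Q_j)$. These are equality constraints.

**List sizes.** There are $2^{O(\ell)}$ clusters of size $\ell$ containing a given atom. Thus a record of size $\ell$ concerning $i$ is specified by an atom number in $[3m]$ and $O(\ell)$ further bits. For a delivery from another party, these bits include the $d\le\ell$ bits naming that party.

Sort the records by atom number and encode the gaps in unary. An entry then takes $\lambda=O(m\log d)$ bits. We can enumerate the lists, and Lemma 1 gives the claimed running time.

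**Soundness.** Suppose all equalities hold, so every record is listed by every party it concerns. By Condition 1 and induction on size, every cluster has the states given by the chosen $J_i$. By Condition 2, every atom lies in a delivered cluster, because merging strictly increases size.

By Condition 3, each component of $J-\Sigma$ therefore appears, with all its incident edges, in some described graph. So does each edge inside $\Sigma$. Hence the gluing of the described graphs along $\Sigma$ contains $J$ as a subgraph. It is equivalent to the gluing of the $R_i$, so $J\in\mathcal C$.

**Completeness.** Take a valid choice. A connected graph of maximum degree three with at least two vertices splits into two connected parts, each with at least a quarter of the vertices.

Split every component of active links in this way until all parts have size at most $4d$. Call these parts the *top clusters*. Each is a whole component or has size at least $d$. Continue splitting them down to single atoms, and record these further splits as merges. Each atom lies in $O(\log d)$ clusters.

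Choose the root of every cluster independently and uniformly. The clusters owned by one party have expected total size $O(m\log d)$, and each has size at most $4d$. By Chernoff's bound, some choice gives every party total size $O(m\log d)$. Likewise, we may assume that each party owns top clusters of total size $O(m)$.

Deliver each component of size at most $4d$ to its owner. Distribute the larger components greedily, with at most $9m$ atoms per party, and deliver their top clusters accordingly.

A merge is at most four times as large as either input. So the records concerning each party have total size $O(m\log d)$. The described graphs glue to $J$, and for the guess consisting of their summaries, all conditions and equalities hold. ∎
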